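\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Bb}{\overline{\mathbb B}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\side}{side}

\title{Uniform spectral gap and orthogeodesic counting under a critical gap at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

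\begin{document}

\begin{abstract}
For Kleinian groups $\Ga_k$ converging geometrically to a nonelementary group $\Ga$, we determine when geodesic loops can be counted uniformly in $k$. If the Bowen--Margulis measures are finite, this happens exactly when their masses and the critical exponents converge. Under a nondegeneracy condition, automatic for Zariski dense $\Ga$, the relative error is uniformly exponentially small exactly when $\de(\Ga)$ exceeds the critical exponent at infinity of the sequence. We deduce uniform power-saving counts of orthogeodesics and closed geodesics, and exponential mixing for every strongly positively recurrent hyperbolic manifold.
\end{abstract}
\maketitle

\section{Introduction}

The critical exponent $\de(\Ga)$ of a Kleinian group $\Ga$ governs the growth of geodesic loops, orthogeodesics and closed geodesics in $\HH^n/\Ga$. We ask when these counts are uniform along a convergent sequence of groups. Suppose that the convergence is strong, and that the limit is geometrically finite with $\de(\Ga)>(n-1)/2$. Then the critical exponents converge \cite{CT,Mc}. Liu and Vargas Pallete \cite{LV} proved that the small eigenvalues converge too. Using \cite{EO,PP}, they obtained a counting formula for orthogeodesics whose relative error tends to zero uniformly. This method relies on the $L^2$ spectrum, which does not see critical exponents below $(n-1)/2$. Some hypothesis is needed, since $\de$ can jump under strong limits \cite{Mc}. We find the exact one. Neither strong convergence nor geometric finiteness is part of it.

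Throughout, Kleinian groups are discrete and torsion-free, and \emph{$\Ga_k\to\Ga$ is a geometrically convergent sequence of Kleinian groups in $\mathrm{Isom}(\HH^n)$ with nonelementary limit}. We use the ball model, with origin $o$, boundary $S$ and closure $\Bb$, and put $|\ga|=d(o,\ga o)$. Let $x_k$ be the image of $o$ in $M_k=\HH^n/\Ga_k$. Let $\de_k,\La_k,\mu_k,m_k$ be the critical exponent, limit set, Patterson--Sullivan probability measure at $o$ and Bowen--Margulis measure of $\Ga_k$. Those of $\Ga$ are $\de,\La,\mu,m$.

Let $\cE_k(R)$ be the set of $\ga\in\Ga_k$ for which some segment from $\bar B(o,R)$ to $\bar B(\ga o,R)$ has its interior disjoint from $\Ga_k\bar B(o,R)$. The \emph{critical exponent at infinity} of the sequence is
\[
\de_\infty=\inf\Big\{\sigma\ge0:\ \limsup_{k\to\infty}\sum_{\ga\in\cE_k(R)}e^{-\sigma|\ga|}<\infty\ \text{ for some }R\Big\}.
\]
For a constant sequence this is the entropy at infinity of Schapira and Tapie \cite{ST}, who call the group \emph{strongly positively recurrent} if $\de_\infty<\de$. Let $q(\Ga)\geq1$ be the dimension of the smallest round sphere containing $\La$. Some results use the condition
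\begin{equation}\tag{N}
q(\Ga_k)<2q(\Ga)\quad\text{for all large }k.
\end{equation}
It holds if $\Ga$ is Zariski dense, if $n=2$, or if the sequence is constant. Since $\de\le q(\Ga)$, it also holds if $\de>(n-1)/2$.

In place of the Lax--Phillips gap we use a gap between the poles of the Poincar\'e series.

\begin{theorem}\label{thm:gap}
Assume $\de_\infty<\de$ and \textup{(N)}. There are $\kappa,C>0$ such that, for all large $k$, the series $\sum_{\ga\in\Ga_k}e^{-s|\ga|}$ continues meromorphically to $\operatorname{Re}s>\de_k-\kappa$ with no pole other than $\de_k$. For $|\operatorname{Re}s-\de_k|<\kappa$ its modulus is at most $C(1+|\operatorname{Im}s|)^3/|s-\de_k|$.
\end{theorem}

We write $\|\cdot\|$ for the total mass of a measure and for the Lipschitz norm of a function (supremum plus Lipschitz constant). If $\|m_k\|<\infty$ and $f,g$ are Lipschitz on $\Bb$, then by Roblin \cite[Th\'eor\`eme 4.1.1]{Ro}
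\begin{equation}\label{eq:count}
\sum_{\ga\in\Ga_k,\ |\ga|\le t}f(\ga o)g(\ga^{-1}o)=\frac{e^{\de_kt}}{\de_k\|m_k\|}\big(\mu_k(f)\mu_k(g)+\mathrm{err}_k(f,g;t)\big),
\end{equation}
where $\mathrm{err}_k\to0$ as $t\to\infty$. We say that \emph{counting is uniform} if, for some $k_0$, the measures $m_k$ with $k\ge k_0$ are finite and $\sup\{|\mathrm{err}_k(f,g;t)|:k\ge k_0,\ \|f\|,\|g\|\le1\}$ tends to $0$. It is uniform \emph{with power saving} if this supremum is at most $Ce^{-\kappa t}$ for all $t\ge0$, for some $C,\kappa>0$.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item If $\de_\infty<\de$, then $\de_k\to\de$, $\|m_k\|\to\|m\|<\infty$, and counting is uniform.
\item If $\de_\infty<\de$ and \textup{(N)} holds, then counting is uniform with power saving.
\item Conversely, if counting is uniform with power saving, then $\de_\infty<\de$.
\end{enumerate}
\end{theorem}

Without a rate there is an exact criterion that does not need (N).

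\begin{theorem}\label{thm:soft}
Suppose that $m$ and all the $m_k$ are finite. Then counting is uniform if and only if $\de_k\to\de$ and $\|m_k\|\to\|m\|$. These conditions are necessary even for uniformity with $f=g=1$, and they fail if $\de_\infty>\de$.
\end{theorem}

In the next statement $\cD_k^\pm$ are uniformly well-positioned convex sets in $M_k$ (Section \ref{sec:convex}), with skinning measures $\sigma_k^\pm$. We let $\mathcal N_k(t)$ be the number of orthogeodesics from $\cD^-_k$ to $\cD^+_k$ of length at most $t$.

\begin{theorem}\label{thm:apps}
Suppose that counting is uniform with power saving. The following hold for large $k$ and $t\ge1$, with $\kappa>0$ and implied constants independent of $k$.
\begin{enumerate}
\item $\displaystyle \mathcal N_k(t)=\frac{e^{\de_kt}}{\de_k\|m_k\|}\big(\|\sigma_k^-\|\,\|\sigma_k^+\|+O(e^{-\kappa t})\big)$.
\item For every large $R$, the number of oriented primitive closed geodesics of length at most $t$ that meet $B(x_k,R)$ is $\operatorname{li}(e^{\de_kt})+O_R(e^{(\de_k-\kappa)t})$.
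\item If $\mathsf g^t$ is the geodesic flow and $F,G$ are Lipschitz functions on $T^1M_k$ supported over $B(x_k,R)$, then
$\int F\cdot G\circ\mathsf g^t\,dm_k=m_k(F)m_k(G)/\|m_k\|+O_R(e^{-\kappa t}\|F\|\|G\|)$.
\end{enumerate}
If counting is merely uniform, then \textup{(1)} holds with a uniform $o(1)$ in place of $O(e^{-\kappa t})$.
\end{theorem}

\begin{corollary}\label{cor:strong}
Suppose that the convergence is strong and $\Ga$ is geometrically finite. Then $\de_\infty\le(n-1)/2$. Moreover $\de_\infty<\de$ in each of the following cases:
\begin{enumerate}
\item $\de>(n-1)/2$;
\item $\Ga$ is convex cocompact;
\item $n=2$;
\item $n=3$, the $M_k$ are orientable, and for some fixed Margulis number their thin parts consist of rank one cusps and of tubes whose complex lengths $\lambda+i\theta$ have $|\theta|/\lambda$ uniformly bounded.
\end{enumerate}
\end{corollary}

Case (1) is the setting of \cite{LV}, where we therefore obtain a power saving. The other cases reach below the threshold $(n-1)/2$. Constant sequences give the following.

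\begin{corollary}\label{cor:single}
A nonelementary Kleinian group is strongly positively recurrent if and only if its Bowen--Margulis measure is finite and \eqref{eq:count} holds with error $O(e^{-\kappa t}\|f\|\|g\|)$ for some $\kappa>0$. In that case its geodesic flow is exponentially mixing on compactly supported Lipschitz functions.
\end{corollary}

For one geometrically finite group, exponential mixing is due to Naud \cite{Na} and Stoyanov \cite{St} in the convex cocompact case, and to Li and Pan \cite{LP} when there are cusps; see also \cite{Kh}. Uniform gaps for congruence covers are studied in \cite{OW,Sa}. As far as we know, Corollary \ref{cor:single} is new for geometrically infinite groups.

\begin{remark}
We do not know whether \textup{(N)} can be removed from Theorem \ref{thm:gap} and Theorem \ref{thm:main}(2). For $n=3$ it excludes only the case where $\La$ lies in a circle and infinitely many $\La_k$ do not. It is used only in the Appendix.
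\end{remark}

Theorem \ref{thm:soft} and Theorem \ref{thm:main}(3) are modelled on the renewal theorems of Erd\H os--Feller--Pollard \cite{EFP} and Kendall \cite{Ke}. For Theorem \ref{thm:gap} we build transfer operators from a partition of unity by shadows, so that no symbolic coding is needed. At high frequencies we use a fractal uncertainty principle. Its proof adapts the version of Dolgopyat's method in \cite{DJ,BLT} to measures that are regular only at most scales. The idea of controlling the remaining scales by recurrence estimates appears in \cite{LPS,Kh}.

\medskip
\noindent{\bf Organization of the paper.} Section 2 contains background. Section 3 proves Theorem \ref{thm:soft} and Theorem \ref{thm:main}(1), and Section 4 proves Theorem \ref{thm:gap}. Section 5 contains the remaining counting results. The uncertainty principle is proved in the Appendix.

\section{Background}

Constants $C,c>0$ never depend on $k$, and estimates are asserted for all large $k$.

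\subsection{Shadows}
For $x,a\in\Bb$ put $[x,a]=(|x-a|^2+(1-|x|^2)(1-|a|^2))^{1/2}$. This is symmetric, $1$-Lipschitz in each variable, and at least $|x-a|$. Put $\ell(\ga)=|\ga|+2\log(1+e^{-|\ga|})$, so that $1-|\ga o|^2=4e^{-\ell(\ga)}$. The conformal factor $|\ga'|$ satisfies
\begin{equation}\label{eq:mob}
|\ga'(x)|=\frac{4e^{-\ell(\ga)}}{[x,\ga^{-1}o]^2},\qquad |\ga x-\ga y|^2=|\ga'(x)||\ga'(y)||x-y|^2,\qquad e^{-\ell(h\ga)}=|h'(\ga o)|e^{-\ell(\ga)}.
\end{equation}
For $A\ge1$ define the shadow
\[
O_A(\ga)=\{y\in\Bb:[y,\ga o]\le4Ae^{-\ell(\ga)}\}=\ga\{x\in\Bb:[x,\ga^{-1}o]\ge1/A\}.
\]
If $y\in O_A(\ga)$, the geodesic $oy$ passes within $C(A)$ of $\ga o$. Conversely, if it passes within $R$ of $\ga o$, then $y\in O_{A(R)}(\ga)$. For $\xi\in S$ we write $\xi_t$ for the point of $o\xi$ at distance $t$ from $o$.

\subsection{Patterson--Sullivan and Bowen--Margulis measures}
A measure $\nu$ on $S$ is \emph{$s$-conformal} for $\Ga$ if $\nu(f)=\nu(|\ga'|^sf\circ\ga)$ for all $\ga\in\Ga$. The measure $\mu$ is $\de$-conformal. Put
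\[
\beta_\eta(x)=\log\frac{1-|x|^2}{|x-\eta|^2},\qquad \omega(a,\eta)=2\log\frac2{|a-\eta|}\geq 0.
\]
A unit vector at $x$ tangent to the geodesic from $\xi$ to $\eta$ has Hopf coordinates $(\xi,\eta,u)$, where $u=\beta_\eta(x)$. The lift of $m$ is $e^{\de\omega(\xi,\eta)}d\mu(\xi)\,d\mu(\eta)\,du$. The action $\ga(\eta,u)=(\ga\eta,u-\log|\ga'(\eta)|)$ on $S\times\R$ preserves $e^{\de u}d\mu\,du$. Besides \eqref{eq:count}, we use the following facts about nonelementary Kleinian groups. (Their length spectra are non-arithmetic, as \cite{Ro} requires.)
\begin{enumerate}
\item[(F1)] A nonzero $s$-conformal measure has $s\ge\de$ \cite{Su}.
\item[(F2)] If $\|m\|<\infty$, then $\Ga$ is divergent, that is, $\sum e^{-\de|\ga|}=\infty$. If $\Ga$ is divergent, then $\mu$ is its only $\de$-conformal probability measure, and the geodesic flow is conservative and ergodic for $m$ \cite[Chapter 1]{Ro}.
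\item[(F3)] If $\|m\|<\infty$, then $\Ga$ acts ergodically on $(S\times\R,d\mu\,du)$ \cite[Chapters 2 and 6]{Ro}.
\item[(F4)] A strongly positively recurrent group has $\|m\|<\infty$ \cite{ST}.
\end{enumerate}

\subsection{Geometric convergence}
The orbits $\Ga_ko$ are uniformly separated. Any subsequential limit of $(\mu_k,\de_k)$ is a conformal probability measure for $\Ga$, so its support contains $\La$. With (F1) this gives
\begin{equation}\label{eq:lower}
\liminf\de_k\ge\de>0,\qquad \mu_k(B(\xi,\rho))\ge c(\rho)\quad(\xi\in\La,\ \rho>0),
\end{equation}
where $k$ is large in terms of $\rho$. Hence there is $A_0$ such that $\mu_k\{\eta:|\eta-a|\ge1/A_0\}\ge c$ for all $a\in\Bb$. By \eqref{eq:mob}, Sullivan's shadow lemma holds uniformly. Also, the shadows $O_A(\ga)$ with $t\le|\ga|\le t+1$ have multiplicity at most $C(A)$. Thus
\begin{equation}\label{eq:shadow}
\mu_k(O_A(\ga))\asymp_Ae^{-\de_k|\ga|}\quad(A\ge A_0),\qquad \sum_{\ga\in\Ga_k,\ t\le|\ga|\le t+1}e^{-\de_k|\ga|}\le C.
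\end{equation}
The convergence is \emph{strong} if the truncated convex cores also converge \cite{LV}. When $\Ga$ is geometrically finite, we use only one consequence of this: for every small $\epsilon$, the $\epsilon$-thick part of the convex core of $M_k$ lies in a ball $B(x_k,R(\epsilon))$.

\subsection{Convex sets}\label{sec:convex}
A convex set in $M_k$ is given by the $\Ga_k$-orbit $\cD_k$ of a nonempty proper closed convex subset of $\HH^n$. Let $P_D$ be the closest point map to $D$. We call $(\cD_k)$ \emph{uniformly well-positioned} if
\begin{enumerate}
\item[(W1)] for each $R$, the number of members of $\cD_k$ meeting $B(o,R)$ stays bounded as $k\to\infty$;
\item[(W2)] for some $R_1$, each $D\in\cD_k$ meets $\Ga_kB(o,R_1)$, and $P_D(\La_k\setminus\partial_\infty D)\subset\Ga_kB(o,R_1)$.
\end{enumerate}
Examples are points and balls at $x_k$, and the strongly convergent well-positioned sets of \cite[Section 2.5]{LV}. The skinning measure is the quotient by $\Ga_k$ of the measures $e^{\de_k\beta_\xi(P_D\xi)}d\mu_k(\xi)$ on $S\setminus\partial_\infty D$, for $D\in\cD_k$. An orthogeodesic is a $\Ga_k$-orbit of pairs in $\cD_k^-\times\cD_k^+$ at positive distance.

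\section{Uniform convergence of measures}

We first show that a critical gap makes long stays far from the orbit exponentially rare.

\begin{lemma}\label{lem:LD}
Assume $\de_\infty<\de$. There are $R_0$ and $\ep>0$ such that
\begin{equation}\label{eq:exc}
\sum_{\ga\in\cE_k(R_0),\ |\ga|\ge t}e^{-\de_k|\ga|}\le Ce^{-\ep t},
\end{equation}
and $\mu_k$-almost every ray returns to $\Ga_kB(o,R_0)$ at arbitrarily large times. Moreover, for each $\theta>0$ there are $R,c,C$ such that for all $T\geq0$
\[
\mu_k\big\{\xi:\operatorname{Leb}\{t\le T:d(\xi_t,\Ga_ko)>R\}\ge\theta T\big\}\le Ce^{-cT}.
\]
\end{lemma}

\begin{proof}
Let $R'\ge R+1$ and $\ga\in\cE_k(R')$. Apart from end pieces of bounded length, the segment from $o$ to $\ga o$ avoids $\Ga_k\bar B(o,R)$. So either $|\ga|$ is bounded, or $\ga=h_1eh_2$ with $e\in\cE_k(R)$ and $|h_1|,|h_2|$ bounded. We may therefore take the radius $R_0$ in the definition of $\de_\infty$ as large as we like. Now \eqref{eq:exc} follows from \eqref{eq:lower}. In particular $\Ga_k$ is strongly positively recurrent, and recurrence follows from (F4) and (F2).

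Let $R=R_0+N$ with $N\geq1$ an integer. A time with $d(\xi_t,\Ga_ko)>R$ lies in a component of $\{t:d(\xi_t,\Ga_ko)>R_0\}$ of length at least $N$. Let $(a_i,b_i)$, $1\le i\le p$, be the components of length at least $N$ with $a_i\le T$. Put $j_i=\lfloor a_i\rfloor$ and $l_i=\lfloor b_i-a_i\rfloor$. Choose $g_io$ and $h_io$ within $R_0$ of $\xi_{a_i}$ and $\xi_{b_i}$, and put $h_0=1$, $j_0=l_0=0$.

Fix the $j_i$ and $l_i$. By \eqref{eq:exc} there are at most $Ce^{(\de_k-\ep)l_i}$ choices for $g_i^{-1}h_i\in\cE_k(R_0)$. By \eqref{eq:shadow} there are at most $Ce^{\de_k(j_i-j_{i-1}-l_{i-1})}$ choices for $h_{i-1}^{-1}g_i$. Since $\xi$ lies in a shadow of $h_p$, the set of $\xi$ with these data has measure at most $C^{p+1}e^{-\ep\sum l_i}$, with $C$ independent of $N$. On the set in the statement we have $\sum l_i\ge\theta T/2$. Its measure is therefore at most
\[
Ce^{-\ep\theta T/4}\Big(1+C\sum_{l\ge N}e^{-\ep l/2}\Big)^{T+1},
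\]
which decays exponentially if $N$ is large.
\end{proof}

Next we set up a renewal equation. A \emph{cutoff} is a compactly supported Lipschitz function $v:\HH^n\to[0,1]$ equal to $1$ on $B(o,R_*)$, where $R_*$ is large in terms of $A_0$. The functions $V=V_k=\sum_{\ga\in\Ga_k}v\circ\ga$ are uniformly bounded and uniformly Lipschitz. Put
\[
r_k(T)=\int\exp\Big(-\int_0^TV(\xi_t)\,dt\Big)d\mu_k(\xi)\quad(T\ge0),\qquad r_k(T)=1\quad(T<0).
\]
Then $r_k$ is nonincreasing and $r_k(T+1)\asymp r_k(T)$. For $a\in\Bb$ and $\eta\in S\setminus\{a\}$, let $z(w)$ be the geodesic from $a$ to $\eta$, parametrized by $w=\beta_\eta(z(w))$. With $\omega=\omega(a,\eta)$, define
\[
H_k(a,u)=\int e^{\de_k\omega}\int_{w\le u+\omega}v(z(w))\exp\Big(-\int_w^{u+\omega}V(z(w'))\,dw'\Big)dw\,d\mu_k(\eta),
\]
and $\bar H_k(u)=\int H_k(a,u)\,d\mu_k(a)$. We define $r,H,\bar H$ for $\Ga$ in the same way.

\begin{lemma}\label{lem:ren}
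For $T\ge0$,
\begin{equation}\label{eq:ren}
1=r_k(T)+\sum_{\ga\in\Ga_k}e^{-\de_k\ell(\ga)}H_k(\ga o,T-\ell(\ga)).
\end{equation}
The function $H_k$ vanishes for $u\le-C$, and its Lipschitz norm on $\Bb\times[u,u+1]$ is at most $Cr_k(u)$. Also $\bar H_k(u)\ge cr_k(u)$ for $u\ge0$. If $\Ga_k$ is divergent, then $\int\bar H_k\,du=\|m_k\|$; in particular $\|m_k\|\ge c$.
\end{lemma}

\begin{proof}
Integrate the identity $1=e^{-\int_0^TV}+\int_0^TV(\xi_t)e^{-\int_t^TV}dt$ against $\mu_k$, and expand $V(\xi_t)=\sum v(\ga\xi_t)$. In the term of $\ga$ put $\eta=\ga\xi$ and $a=\ga o$. By \eqref{eq:mob}, $d\mu_k(\xi)=e^{\de_k(\omega-\ell(\ga))}d\mu_k(\eta)$ and $\ga\xi_t=z(t+\omega-\ell(\ga))$. This gives \eqref{eq:ren}.

If $v(z(w))\ne0$, then $\omega$ and $|w|$ are bounded. Use the upper half-space model with $\eta=\infty$, in which $z(w')$ has height $e^{w'}$. It shows that $d(z(w'),\eta_{w'})\le Ce^{-w'}$ for $w'\geq0$, and that $z(w')$ is locally $Ce^{-w'}$-Lipschitz in $a$. So the exponential factor in $H_k$ is comparable to $\exp(-\int_0^uV(\eta_t)dt)$, and its logarithm is uniformly Lipschitz in $(a,u)$. The upper bounds follow. For the lower bound, restrict to $a\in S$ with $|a-\eta|\ge1/A_0$ and to $w\in[-1,0]$, where $v(z(w))=1$.

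Finally, regard $V$ as a function on $T^1M_k$, and put $\tau=\int_0^\infty\exp(-\int_0^uV\circ\mathsf g^t\,dt)\,du$. In Hopf coordinates, $\int\bar H_k\,du=m_k(V\tau)$. By invariance of $m_k$ this equals $m_k\big(1-\exp(-\int_{-\infty}^0V\circ\mathsf g^t\,dt)\big)$, which is $\|m_k\|$ by (F2).
\end{proof}

\begin{proposition}\label{prop:R}
We have $\de_\infty<\de$ if and only if $r_k(T)\le Ce^{-cT}$ for some cutoff. In that case $\de_k\to\de$, $\mu_k\to\mu$ and $\|m_k\|\to\|m\|<\infty$.
\end{proposition}

\begin{proof}
If $\de_\infty<\de$, apply Lemma \ref{lem:LD} with $\theta=1/2$ and take $v=1$ on $B(o,R)$.

Suppose conversely that $r_k(T)\le Ce^{-cT}$. The bound passes to any subsequential limit $(\mu',\de')$ of $(\mu_k,\de_k)$. So $\mu'$-almost every point lies in infinitely many shadows $O_A(\ga)$, $\ga\in\Ga$, for a fixed $A$. By Borel--Cantelli, $\sum_\Ga e^{-\de'|\ga|}=\infty$. By (F1) and (F2), $\de'=\de$, $\Ga$ is divergent, and $\mu'=\mu$. The same argument shows that $\Ga_k$ is divergent. Now $H_k\to H$ locally uniformly, so Lemma \ref{lem:ren} and dominated convergence give $\|m_k\|\to\|m\|<\infty$.

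Choose $R$ with $\operatorname{supp}v\subset B(o,R-1)$. If $\ga\in\cE_k(R)$ and $\xi\in O_{A_0}(\ga)$, then $V(\xi_t)=0$ for $C\le t\le|\ga|-C$. Hence the sum of $e^{-\de_k|\ga|}$ over $\ga\in\cE_k(R)$ with $t\le|\ga|\le t+1$ is at most $Cr_k(t)\le Ce^{-ct}$. Since $\de_k\to\de$, we get $\de_\infty<\de$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:soft}]
Suppose that \eqref{eq:count} is uniform for $f=g=1$. For all but countably many $t$, its left side equals that of $\Ga$ once $k$ is large. So for every $\epsilon>0$ and almost every large $t$,
\[
\limsup_k\Big|(\de_k-\de)t-\log\frac{\de_k\|m_k\|}{\de\|m\|}\Big|\le\epsilon .
\]
Comparing two distant values of $t$ gives $\de_k\to\de$, and then $\|m_k\|\to\|m\|$. By \eqref{eq:shadow} we always have $\de_\infty\le\limsup\de_k$, so this is impossible if $\de_\infty>\de$.

Suppose now that $\de_k\to\de$ and $\|m_k\|\to\|m\|$. By (F2), $\mu_k\to\mu$, so $H_k\to H$ locally uniformly. The integrals of $\bar H_k\ge0$ converge, so $\bar H_k\to\bar H$ in $L^1(\R)$. By Lemma \ref{lem:ren},
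\begin{equation}\label{eq:tight}
\lim_{U\to\infty}\limsup_k\int_U^\infty r_k(u)\,du=0.
\end{equation}
Along any subsequence let $t_k\to\infty$, and let $\nu_k$ be the measure on $\Bb^2\times\R$ with mass $e^{-\de_k\ell(\ga)}$ at $(\ga o,\ga^{-1}o,\ell(\ga)-t_k)$ for each $\ga\in\Ga_k$. By \eqref{eq:shadow} we may assume that $\nu_k$ converges vaguely to a measure $\nu$ on $S^2\times\R$.

For continuous $g\ge0$, let $\nu_g$ be the measure on $S\times\R$ obtained by integrating $g$ in the second variable. Let $h_k\in\Ga_k$ tend to $h\in\Ga$. Replacing $\ga$ by $h_k\ga$ moves $\ga^{-1}o$ by $O(e^{-|\ga|})$. So \eqref{eq:mob} shows that $e^{\de u}\nu_g$ is $\Ga$-invariant. The shadow lemma gives $\nu_g(X\times[u,u+1])\le C\mu(X)\sup g$ for Borel sets $X$. Hence the convolution of $\nu_g$ in $u$ with any bump function has a bounded $\Ga$-invariant density with respect to $d\mu\,du$. By (F3) this density is constant, so $\nu_g$ is a multiple of $d\mu\,du$. The symmetry $\ga\mapsto\ga^{-1}$ now gives $\nu=c_0\,d\mu\,d\mu\,du$ for a constant $c_0$.

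By \eqref{eq:tight} we can pass to the limit in \eqref{eq:ren} with $T=t_k$. This yields $1=c_0\int\bar H=c_0\|m\|$. Integrating $f\otimes g\otimes e^{\de_ku}1_{u\le0}$ against $\nu_k$ shows that $\mathrm{err}_k(f,g;t_k)\to0$. By Arzel\`a--Ascoli this is uniform over $\|f\|,\|g\|\le1$. Since \eqref{eq:count} holds for each fixed $k$, counting is uniform.
\end{proof}

Theorem \ref{thm:main}(1) follows from Proposition \ref{prop:R} and Theorem \ref{thm:soft}.

\section{Uniform spectral gap}

In this section $\de_\infty<\de$ and (N) hold. We take $\ep\le\min(1,\de)/2$ in Lemma \ref{lem:LD}, and write $s=\sigma+ib$ with $\de_k-\ep/2<\sigma<\de_k+1$. Let $\mathcal B$ be the space of $\frac12$-H\"older functions on $\Bb$, with the equivalent norms $\|f\|_b=\sup|f|+[f]_{1/2}/(1+|b|)$. Given $g$ with $\|g\|\le1$, define $E_s\in\mathcal B^*$ for $\sigma>\de_k$ by
\[
E_s(f)=\sum_{\ga\in\Ga_k}e^{-s\ell(\ga)}f(\ga o)g(\ga^{-1}o).
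\]

\begin{proposition}\label{prop:E}
There are $\kappa,C>0$, independent of $g$, such that $(s-\de_k)E_s$ continues holomorphically to $\sigma>\de_k-\kappa$, and $|(s-\de_k)E_s(f)|\le C(1+|b|)^2\|f\|$ for $|\sigma-\de_k|<\kappa$.
\end{proposition}

Theorem \ref{thm:gap} is the case $g=1$, $f(x)=(2/(1+|x|))^{2s}$. The rest of the section proves the proposition.

\subsection{Transfer operators}
Fix $A\ge A_0$ such that $y\in O_A(\ga)$ whenever $oy$ meets $\bar B(\ga o,R_0+1)$. Let $\phi_\ga:\Bb\to[0,1]$ be $Ce^{|\ga|}$-Lipschitz, equal to $1$ on $O_A(\ga)$ and to $0$ off $O_{2A}(\ga)$. Given $T\ge1$, list the $\ga\in\Ga_k$ with $|\ga|\ge T$ in an order $\prec$ of nondecreasing $|\ga|$, and put
\[
p_\ga=\max_{h\preceq\ga}\phi_h-\max_{h\prec\ga}\phi_h,\qquad \cA=\{\ga:p_\ga\not\equiv0\},
\]
where an empty maximum is $0$. Then $0\le p_\ga\le\phi_\ga$, and $p_\ga$ is $Ce^{|\ga|}$-Lipschitz. The sum $\sum p_\ga$ is at most $1$. It equals $1$ at the points $ho$ with $|h|\ge T$, and $\mu_k$-almost everywhere. Constants below are independent of $T$ unless indicated. We claim that
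\begin{equation}\label{eq:A}
\sum_{\ga\in\cA,\ |\ga|\ge T+l}e^{-\de_k|\ga|}\le Ce^{-\ep l}\qquad(l\ge0).
\end{equation}
Indeed, if $p_\ga(y)>0$, then $oy$ passes boundedly close to $\ga o$ and misses $\bar B(ho,R_0+1)$ for $T\le|h|<|\ga|$. So the segment from $o$ to $\ga o$ avoids $\Ga_k\bar B(o,R_0)$ at times in $[T+R_0,|\ga|-C]$. Unless $|\ga|\le T+C$, we can thus write $\ga=h_1eh_2$ with $e\in\cE_k(R_0)$, $|h_1|\le T+C$, $|h_2|\le C$ and $|\ga|=|h_1|+|e|+O(1)$. By \eqref{eq:shadow} and \eqref{eq:exc}, these elements contribute at most $C\sum_{j\le T+C}e^{-\ep(T+l-j)}$. This proves the claim.

The functions $w_\ga=p_\ga\circ\ga$ are supported where $[x,\ga^{-1}o]\ge1/2A$, and there $|\ga'|\asymp e^{-|\ga|}$. Hence they are uniformly Lipschitz, and $u_\ga=w_\ga|\ga'|^s$ satisfies $\|u_\ga\|_b\le Ce^{-\sigma|\ga|}$. Define
\[
\cL_sf=\sum_{\ga\in\cA}u_\ga\cdot f\circ\ga,\qquad \cK_sf=\sum_{\ga\in\cA}f(\ga o)\,u_\ga .
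\]
On the support of $w_\ga$, the function $f\circ\ga-f(\ga o)$ has supremum and H\"older seminorm at most $Ce^{-|\ga|/2}[f]_{1/2}$. So \eqref{eq:A} gives
\begin{equation}\label{eq:LK}
\|\cK_sf\|_b\le Ce^{(\de_k-\sigma)T}\sup_{d(o,x)\ge T}|f(x)|,\qquad \|\cL_s-\cK_s\|_b\le C(1+|b|)e^{(\de_k-\sigma-1/2)T}.
\end{equation}
Both operators are holomorphic in $s$. The first bound also holds for $\|\cK_sf\|/(1+|b|)$, so $\cK_s$ is compact.

By \eqref{eq:mob}, for $h\in\Ga_k$ and $\sigma>\de_k$,
\[
E_s(f)-E_s(|h'|^sf\circ h)=\sum_\ga e^{-s\ell(h\ga)}f(h\ga o)\big(g(\ga^{-1}h^{-1}o)-g(\ga^{-1}o)\big),
\]
and the last factor has modulus at most $4e^{-|\ga|}/[h^{-1}o,\ga o]$. So the series converges on our whole strip, and
\begin{equation}\label{eq:conf}
|E_s(f-|h'|^sf\circ h)|\le C(|h|)\sup|f|.
\end{equation}
Apply the same identity to $p_hf$, for $h\in\cA$. Nonzero terms now have $[h^{-1}o,\ga o]\ge1/2A$, so the series is at most $Ce^{-\sigma|h|}\sup|f|$. Sum over $h$, and add the finite sum $E_s((1-\sum p_h)f)$, which involves only $|\ga|<T$. We obtain
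\begin{equation}\label{eq:Q}
E_s(1-\cL_s)=Q_s,\qquad |Q_s(f)|\le CTe^{|\de_k-\sigma|T}\sup|f|,
\end{equation}
with $Q_s$ holomorphic on the strip.

For $b$ in a bounded interval and $T$ large, $\|\cL_s-\cK_s\|_b\le1/2$ and $\|\cL_{\de_k+1/2}\|_0<1$. By the analytic Fredholm theorem, $E_s=Q_s(1-\cL_s)^{-1}$ is meromorphic on the strip. The relations \eqref{eq:conf} and \eqref{eq:Q}, for every $T$, persist by analytic continuation.

\subsection{High frequencies}
The following estimate is proved in the Appendix.

\begin{proposition}\label{prop:FUP}
For each $r_0>0$ there are $\alpha,C>0$ such that
\[
\Big|\iint|\xi-\eta|^{-2ib}F(\xi)G(\eta)\,d\mu_k(\xi)\,d\mu_k(\eta)\Big|\le C|b|^{-\alpha}
\]
for $|b|\ge1$ and all Borel functions $F,G$ bounded by $1$ whose supports are at distance at least $r_0$.
\end{proposition}

Let $|b|$ be large, $|\sigma-\de_k|\le\kappa\le\ep/4$, and $T=4\log|b|$. By \eqref{eq:LK}, $\|\cK_s\|_b\le C|b|^{4\kappa}$ and $\|\cL_s-\cK_s\|_b\le C|b|^{4\kappa-1}$. If $\sup|f|\le1$, then
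\[
\|\cK_s^2f\|_b\le C\sum_{h\in\cA}e^{-\sigma|h|}\Big|\sum_{\ga\in\cA}u_\ga(ho)f(\ga o)\Big|.
\]
By \eqref{eq:A}, terms with $|h|>2T$ or $|\ga|>2T$ contribute $O(|b|^{8\kappa-2\ep})$. The remaining terms contribute at most $C|b|^{16\kappa}|\Sigma|$, where
\[
\Sigma=\sum_{h,\ga\in\cA,\ |h|,|\ga|\le2T}a_ha'_\ga\, e^{-\de_k|h|-\de_k|\ga|}\,W_\ga(ho)\,[ho,\ga^{-1}o]^{-2ib}.
\]
Here $|a_h|,|a'_\ga|\le1$, and $W_\ga=w_\ga\,[\cdot,\ga^{-1}o]^{-2\sigma}$ is uniformly Lipschitz.

Cut $\Bb$ into $O(\lambda^{-n})$ cells $X$ of small diameter $\lambda$, and pick $x_X\in X$. Replacing $W_\ga(ho)$ by $W_\ga(x_X)$ for $ho\in X$ changes $\Sigma$ by $O(\lambda)$. For each cell put
\[
F=\sum_{ho\in X}a_he^{-\de_k|h|}\frac{1_{O_A(h)}}{\mu_k(O_A(h))},\qquad G=\sum_\ga a'_\ga W_\ga(x_X)e^{-\de_k|\ga|}\frac{1_{O_A(\ga^{-1})}}{\mu_k(O_A(\ga^{-1}))},
\]
with the same ranges of summation as in $\Sigma$. By the shadow lemma and bounded multiplicity, $|F|,|G|\le CT$. Their supports in $S$ are at distance at least $1/4A$. For $\xi\in O_A(h)\cap S$ and $\eta\in O_A(\ga^{-1})\cap S$ we have $[ho,\ga^{-1}o]=|\xi-\eta|+O(e^{-T})$. So the contribution of $X$ is the integral in Proposition \ref{prop:FUP}, up to $O(|b|e^{-T})$. Therefore
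\[
|\Sigma|\le C\lambda+C\lambda^{-n}(T^2|b|^{-\alpha}+|b|^{-3}).
\]
Taking $\lambda$ to be a small negative power of $|b|$ gives $|\Sigma|\le C|b|^{-\alpha'}$, with $\alpha'>0$ independent of $\kappa$. So for $\kappa$ small there is $b_0$ such that $\|\cL_s^2\|_b\le1/2$ when $|b|\ge b_0$. Then $\|(1-\cL_s)^{-1}\|_b\le C|b|^{4\kappa}$. By \eqref{eq:Q}, $E_s$ has no pole in this range, and $|E_s(f)|\le C|b|\,\|f\|$.

\subsection{Low frequencies}
It remains to bound $|s-\de_k|\,\|E_s\|_{\mathcal B^*}$ at regular points with $|b|\le b_0$ and $|\sigma-\de_k|$ small. Such a bound also excludes poles other than a simple one at $\de_k$. If there is no such bound, then along a subsequence there are functions $g_k$ and regular points $s_k\to\de+ib$ with $|s_k-\de_k|\,\|E_{s_k}\|_{\mathcal B^*}\to\infty$. We construct $U_k\in\mathcal B^*$ with norms tending to $1$ such that
\begin{equation}\label{eq:U}
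\|U_k(1-\cL_{s_k})\|_{\mathcal B^*}\to0\ \text{ for each fixed }T,\qquad U_k(f-|h_k'|^{s_k}f\circ h_k)\to0
\end{equation}
whenever $f$ is Lipschitz and $h_k\in\Ga_k$ converges. If $b\ne0$, take $U_k=E_{s_k}/\|E_{s_k}\|_{\mathcal B^*}$ and use \eqref{eq:conf} and \eqref{eq:Q}.

If $b=0$, write $E_{s_k}=a_k\mu_k+F_k$ with $F_k(1)=0$. Put $y_k=|a_k(s_k-\de_k)|$ and $Z_k=\|F_k\|_{\mathcal B^*}+y_k$, so that $Z_k\to\infty$. Since $\mu_k\cL_{\de_k}=\mu_k$, equation \eqref{eq:Q} reads
\begin{equation}\label{eq:F}
F_k(1-\cL_{s_k})=Q_{s_k}+a_k\,\mu_k(\cL_{s_k}-\cL_{\de_k}).
\end{equation}
Evaluate this at the function $1$, with $T$ fixed. The derivative of $s\mapsto\mu_k(\cL_s1)$ at $\de_k$ is $\sum\mu_k(w_\ga|\ga'|^{\de_k}\log|\ga'|)\le-T+C$, and the second derivative is $O_T(1)$ nearby. So \eqref{eq:LK} gives
\[
y_k(T-C-o(1))\le C\|F_k\|_{\mathcal B^*}+O_T(1)\qquad(k\to\infty).
\]
As $T$ is arbitrary, $y_k/Z_k\to0$. By \eqref{eq:F}, \eqref{eq:conf} and the conformality of $\mu_k$, the functionals $U_k=F_k/Z_k$ satisfy \eqref{eq:U}. In this case we also have $U_k(1)=0$.

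Bounded sets of Lipschitz functions are precompact in $\mathcal B$. So we may assume that $U_k$ converges uniformly on such sets to a functional $U$. Fix $T$ with $\|\cL_{s_k}-\cK_{s_k}\|_0\le1/2$. By \eqref{eq:U}, $\|U_k\cK_{s_k}\|_{\mathcal B^*}\ge1/2-o(1)$. The operators $\cK_{s_k}$ map the unit ball of $\mathcal B$ into a fixed bounded set of Lipschitz functions, so $U\ne0$. Next, \eqref{eq:U} and \eqref{eq:LK} give
\[
|U(f)|\le C\sup_{d(o,x)\ge T}|f(x)|+Ce^{-T/2}\|f\|\qquad\text{for every }T.
\]
So $U$ is a complex measure on $S$, and $U(f)=U(|h'|^{\de+ib}f\circ h)$ for $h\in\Ga$. Its total variation is $\de$-conformal. By (F2), $U=\varphi\mu$ for some $\varphi$, and $\varphi\circ h=|h'|^{ib}\varphi$. Then $\varphi(\xi)e^{ibu}$ is $\Ga$-invariant on $S\times\R$. By (F3), $b=0$ and $\varphi$ is a nonzero constant. This contradicts $U(1)=0$ and proves Proposition \ref{prop:E}. \qed

\section{Application: uniform orthogeodesic counting}

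\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
We may assume $f,g\ge0$ and $\|f\|,\|g\|\le1$. Let $N(t)=\sum_{\ell(\ga)\le t}f(\ga o)g(\ga^{-1}o)$. Its third integral is
\[
N_3(t)=\frac1{2\pi i}\int_{\sigma=\de_k+\kappa/2}E_s(f)e^{st}s^{-4}\,ds .
\]
By Proposition \ref{prop:E} we can move the contour to $\sigma=\de_k-\kappa/2$. This gives $N_3(t)=a_k\de_k^{-3}e^{\de_kt}+O(e^{(\de_k-\kappa/2)t})$ with $a_k$ bounded. Take third differences with step $e^{-\kappa t/8}$. Since $N$ is monotone, we get $N(t)=a_ke^{\de_kt}+O(e^{(\de_k-\kappa/8)t})$. Finally, $\ell(\ga)$ is an increasing function of $|\ga|$ equal to $|\ga|+O(e^{-|\ga|})$, the constant $a_k$ is identified by \eqref{eq:count}, and $\|m_k\|$ is bounded.
\end{proof}

\begin{lemma}\label{lem:approx}
Suppose that counting is uniform with power saving. Let $\Psi$ be Lipschitz on $\Bb^2\times\R$ and supported in $|u|\le C$. Let $\psi,\varphi$ be Lipschitz on $\Bb^2$, with $\varphi$ real and $\|\varphi\|\le C$. Then, after decreasing $\kappa$, for $t\ge0$,
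\begin{align}
\sum_\ga e^{-\de_k\ell(\ga)}\Psi(\ga o,\ga^{-1}o,\ell(\ga)-t)&=\frac1{\|m_k\|}\int\Psi\,d\mu_k\,d\mu_k\,du+O(e^{-\kappa t}\|\Psi\|),\label{eq:smooth}\\
\sum_{|\ga|\le t+\varphi(\ga o,\ga^{-1}o)}\psi(\ga o,\ga^{-1}o)&=\frac{e^{\de_kt}}{\de_k\|m_k\|}\Big(\int\psi e^{\de_k\varphi}\,d\mu_k\,d\mu_k+O(e^{-\kappa t}\|\psi\|)\Big).\label{eq:sharp}
\end{align}
If counting is merely uniform, the same holds with a uniform $o(1)$ in place of $e^{-\kappa t}$.
\end{lemma}

\begin{proof}
Taking $f=g=1$ and a fixed $t$ in \eqref{eq:count} bounds $\|m_k\|$ from above, and Lemma \ref{lem:ren} bounds it from below. Take a partition of unity $(f_i)$ on $\Bb$ by $O(\lambda^{-n})$ functions with supports of diameter at most $\lambda$ and $\|f_i\|=O(1/\lambda)$. Cut the $u$-axis into intervals of length $\lambda$. On each resulting box, bound the functions above and below by constants, and apply \eqref{eq:count} to $(f_i,f_j)$. The total normalized error is $O(\lambda+\lambda^{-2n-3}e^{-\kappa t})$. Now optimize $\lambda$. In the second case let $t\to\infty$ and then $\lambda\to0$.
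\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
Fix a cutoff. Write $H_k=\sum_{i\in\mathbb Z}H_{k,i}$, where $H_{k,i}=H_k\cdot\max(0,1-|u-i|)$. By Lemma \ref{lem:ren}, $\|H_{k,i}\|\le Cr_k(i)$. The integrals $I_i=\int H_{k,i}\,d\mu_k\,du$ add up to $\|m_k\|$, and $I_i\ge cr_k(i)$ for $i\ge1$. Take $T\geq0$ to be an integer in \eqref{eq:ren}. The pieces with $i>T$ contribute nothing, since $\ell>0$. To the others we apply \eqref{eq:smooth} with $t=T-i$. This gives
\[
1=r_k(T)+\frac1{\|m_k\|}\sum_{i\le T}I_i+O(Y_T),\qquad Y_T=\sum_{i=0}^Te^{-\kappa(T-i)}r_k(i).
\]
Since $\|m_k\|$ is bounded, $X_T=\sum_{i>T}r_k(i)$ satisfies $X_T\le CY_T$. Therefore
\[
(X_T+Y_T)-(X_{T+1}+Y_{T+1})=(1-e^{-\kappa})Y_T\ge c(X_T+Y_T).
\]
As $Y_0=1$, we get $r_k(T)\le Y_T\le Ce^{-cT}$. Proposition \ref{prop:R} gives $\de_\infty<\de$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:apps}]
We pass from equidistribution to these statements in the manner of \cite{Ro,PP}. If $v$ is a cutoff equal to $1$ on $B(o,R)$, then $\chi=v/\max(V,1)$ is uniformly Lipschitz, and $\sum_\ga\chi\circ\ga=1$ on $\Ga_kB(o,R)$.

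(1) We first locate the orthogeodesics. Let $D\in\cD^\pm_k$, and let $z$ be boundedly close to the convex hull of $\La_k$, with $d(z,D)$ larger than a suitable constant. Then $z$ is boundedly close to a geodesic with ends in $\La_k$. By convexity, the distance to $D$ is nondecreasing along one of the two halves of this geodesic that start near $z$. That half projects to a set of bounded diameter in $D$. So by (W2), $P_Dz$ is boundedly close to $\Ga_ko$.

Given $D^\pm\in\cD_k^\pm$, join points of $D^-$ and $D^+$ lying in $\Ga_kB(o,R_1)$ by a segment. By \eqref{eq:lower}, this segment stays boundedly close to the hull. If $d(D^-,D^+)>t_0$, with $t_0$ a large constant, the segment passes boundedly close to every point of the common perpendicular. So both feet lie in $\Ga_kB(o,R)$ for a fixed $R$. If $d(D^-,D^+)\le t_0$, the segment stays boundedly close to $D^-\cup D^+$. Either its end on $D^+$ is boundedly close to $D^-$, or the previous paragraph applies at the first point where it reaches a suitable fixed distance from $D^-$. In both cases some orbit point is boundedly close to both sets, and by (W1) there are only $O(1)$ such orthogeodesics. Hence
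\[
\mathcal N_k(t)=O(1)+\sum_{D^-,D^+}\ \sum_{\ga:\ t_0<d(D^-,\ga D^+)\le t}\chi(z^-)\chi(z^+).
\]
Here $D^\pm$ run over the boundedly many members meeting $\operatorname{supp}\chi$, and $z^-,\ga z^+$ are the feet of the perpendicular from $D^-$ to $\ga D^+$.

The map $P_D$ contracts by a factor $1/\cosh d(x,D)$ at $x$. It follows that $\chi\circ P_D$ extends to a uniformly Lipschitz function on $\Bb$. Similarly, $\varphi_D(x)=d(o,x)-d(x,D)$ is uniformly Lipschitz for the Euclidean metric where $P_Dx$ is bounded, with boundary values $\beta_\xi(P_D\xi)$. For $z$ bounded we have $|\ga z-\ga o|=O(e^{-|\ga|})$. So for $|\ga|$ large, and up to errors $O(e^{-|\ga|})$, the weight $\chi(z^-)\chi(z^+)$ equals $\chi(P_{D^-}\ga o)\chi(P_{D^+}\ga^{-1}o)$, and where either weight is nonzero
\[
d(D^-,\ga D^+)=|\ga|-\varphi_{D^-}(\ga o)-\varphi_{D^+}(\ga^{-1}o).
\]
Terms with $|\ga|\le t/2$ contribute $O(e^{\de_kt/2})$. Now apply \eqref{eq:sharp}, and note that by (W2) the sum over $D\in\cD_k^\pm$ of $\mu_k(e^{\de_k\varphi_D}\chi\circ P_D)$ is $\|\sigma_k^\pm\|$. This also proves the last sentence of the theorem.

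(2) By Theorem \ref{thm:main}(3), $\de_\infty<\de$. Let $R-1$ be large enough for Lemma \ref{lem:LD} with $\theta=1/2$, and take $v=1$ on $B(o,R+1)$. Let $\tau$ be as in the proof of Lemma \ref{lem:ren}, and let $\tau_U$ be the same integral taken over $0\le u\le U$. On a closed geodesic $\mathsf c$ with $\int_{\mathsf c}V>0$, the argument of that lemma shows that $\int_{\mathsf c}V\tau$ is the length of $\mathsf c$.

Let $\psi(\eta,\xi)$ be the integral of $v\tau_U$ over the geodesic from $\xi$ to $\eta$. It extends to $\Bb^2$, vanishing near the diagonal, with $\|\psi\|\le Ce^{2U}$. If $|\ga|$ is large and $|\ga o-\ga^{-1}o|\ge c$, then $\ga$ is loxodromic. Up to errors $O(e^{-|\ga|})$, its fixed points $\ga^\pm$ are $\ga^{\pm1}o$ and its translation length is $|\ga|-\omega(\ga o,\ga^{-1}o)$. Sum $\psi(\ga^+,\ga^-)$ over the $\ga$ of translation length at most $t$. Non-primitive elements contribute $O(te^{\de_kt/2})$, so \eqref{eq:sharp} gives
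\[
\sum_{\mathsf c}\int_{\mathsf c}V\tau_U=\frac{e^{\de_kt}}{\de_k\|m_k\|}\big(m_k(V\tau_U)+O(e^{2U-\kappa t})\big),
\]
where $\mathsf c$ runs over primitive closed geodesics of length at most $t$. By Lemma \ref{lem:ren} and Proposition \ref{prop:R}, $m_k(V\tau_U)=\|m_k\|+O(e^{-cU})$.

By Lemma \ref{lem:LD} and the shadow lemma, only $O(e^{(\de_k-c)t})$ of these $\mathsf c$ meet $\operatorname{supp}V$ and miss $B(x_k,R)$. If $\mathsf c$ meets $B(x_k,R)$, then $\int_{\mathsf c}V\ge c$, so $\tau-\tau_U\le Ct\exp(-\int_0^UV\circ\mathsf g^u\,du)$ on $\mathsf c$. By the shadow lemma again, replacing $\tau_U$ by $\tau$ on these geodesics costs $O(te^{\de_kt}r_k(U)+te^{\de_kU})$. Take $U=\kappa t/4$. The total length of the $\mathsf c$ meeting $B(x_k,R)$ is then $e^{\de_kt}/\de_k+O(e^{(\de_k-c)t})$. Their lengths are bounded below, and partial summation gives (2).

(3) Lift $F,G$ and multiply by $\chi$. In Hopf coordinates, extend the results to Lipschitz functions $\tilde F,\tilde G$ on $\Bb^2\times\R$ with compact support off the diagonal. The correlation is $\sum_\ga\int\tilde F\cdot\tilde G\circ\ga^{-1}\mathsf g^t\,d\tilde m_k$, where $\tilde m_k$ is the lift of $m_k$. Only terms with $|\ga|=t+O(1)$ occur. In the term of $\ga$, write the integration variable as $(\xi,\ga\eta,u)$. On the support of the integrand, $\ga\eta=\ga o+O(e^{-t})$ and $\ga^{-1}\xi=\ga^{-1}o+O(e^{-t})$. By \eqref{eq:mob}, the term equals $e^{-\de_k\ell(\ga)}\big(\Psi(\ga o,\ga^{-1}o,\ell(\ga)-t)+O(e^{-t}\|F\|\|G\|)\big)$, where
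\[
\Psi(a,a',u')=\int\tilde F(\xi,a,u)\,\tilde G(a',\eta,u+\omega(a',\eta)-u')\,e^{\de_k(\omega(\xi,a)+\omega(a',\eta))}\,d\mu_k(\xi)\,d\mu_k(\eta)\,du .
\]
Since $\int\Psi\,d\mu_k\,d\mu_k\,du'=m_k(F)m_k(G)$, the claim follows from \eqref{eq:smooth}.
\end{proof}

Corollary \ref{cor:single} follows from Theorem \ref{thm:main} and Theorem \ref{thm:apps}(3) for a constant sequence.

\begin{proof}[Proof of Corollary \ref{cor:strong}]
Fix a small $\epsilon$ and let $R\geq R(\epsilon)+1$. Choose $o_k$ in the convex hull of $\La_k$ at bounded distance from $o$. Let $\ga\in\cE_k(R)$ with $|\ga|$ large. Apart from bounded end pieces, the segment from $o_k$ to $\ga o_k$ lies in one component $\mathcal T$ of the lifted $\epsilon$-thin part. So $\mathcal T$ and $\ga^{-1}\mathcal T$ both meet a fixed ball about $o$. Each component meeting this ball is determined by a nontrivial $h\in\Ga_k$ with $|h|\le C$ that moves some point of the ball by at most $\epsilon$. So there are boundedly many such components. If $\Ga$ is convex cocompact and $\epsilon$ is small, there are none for large $k$, and $\de_\infty=0$.

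In general, apart from boundedly many elements, $\cE_k(R)$ lies in boundedly many cosets $Ph$, where $P=\operatorname{Stab}(\mathcal T)$ is elementary by the Margulis lemma. We count the $p\in P$ with $d(x,py)\le t$, where $\{x,y\}=\{o,ho\}$. The group $P$ preserves a family of concentric horoballs, or of tubes about a geodesic. After exchanging $x$ and $y$, we may assume that $x$ is not inside the member whose boundary $\Sigma$ contains $y$. Projecting $x$ to $\Sigma$ does not increase $d(x,py)$, so we may assume $x\in\Sigma$.

On a horosphere, $d\le t$ implies that the intrinsic distance is at most $e^{t/2}$. On the boundary of a tube of radius $\rho$, two points that differ by $u$ along the axis and by an angle $\vartheta$ satisfy
\[
\sinh^2(d/2)=\cosh^2\rho\,\sinh^2(u/2)+\sinh^2\rho\,\sin^2(\vartheta/2).
\]
So both $|u|\cosh\rho$ and $\vartheta\sinh\rho$ are $O(e^{t/2})$. Since $Py$ is uniformly separated, in both cases there are $O(e^{(n-1)t/2})$ such $p$. Hence $\de_\infty\le(n-1)/2$.

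In case (4) the count is $O(e^{t/2})$. Indeed, for a cusp $Py$ lies on a line. For a tube, separation and $|\theta|\le C\lambda$ force $\lambda\cosh\rho\ge c$. So $\de_\infty\le1/2$ in cases (3) and (4). If $\Ga$ is not convex cocompact, it contains a parabolic element, and then $\de>1/2$ by \cite{Be}.
\end{proof}

\section*{Appendix: proof of Proposition \ref{prop:FUP}}

Put $\Phi(x,y)=-2\log|x-y|$ and $q=q(\Ga)$. With $e=(x-y)/|x-y|$ we have
\[
\partial_x\partial_y\Phi=2|x-y|^{-2}(\mathrm{Id}-2ee^{\top}).
\]
Constants may depend on $r_0$. Take $R$ from Lemma \ref{lem:LD} with $\theta=1/100$, and call $t$ \emph{good} for $\xi\in\La_k$ if $d(\xi_t,\Ga_ko)\le R$. In this Appendix, balls around points of $S$ are Euclidean.

\medskip\noindent{\bf Step 1: the measure at a good scale.} There is $C_1$ with the following property. For each $\rho>0$ and large $k$, if $t\ge C_1$ is good for $\xi$, then there are $z_0,\dots,z_q\in\La_k\cap B(\xi,C_1e^{-t})$ with
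\[
|(z_1-z_0)\wedge\dots\wedge(z_q-z_0)|\ge e^{-qt}/C_1,\qquad \mu_k(B(z_i,\rho e^{-t}))\ge c(\rho)e^{-\de_kt}.
\]

To see this, take $\ga\in\Ga_k$ with $d(\ga o,\xi_t)\le R$. As a M\"obius map of $\R^n$, it is the unit inversion $\iota_a$ centered at $a=\ga^{-1}(\infty)$, followed by a similarity of ratio $\asymp e^{-t}$. Here $1\le|a|\le2$. By the definition of $q$, the set $\iota_a(\La\setminus\{a\})$ lies in no affine $(q-1)$-plane. By compactness in $a$, there are $q+1$ points of $\La$ at distance at least $c$ from $a$ whose images under $\iota_a$ span a simplex of volume at least $c$. By \eqref{eq:lower} we can move them slightly into $\La_k$. Let the $z_i$ be their images under $\ga$. The mass bound follows from \eqref{eq:lower} and conformality.

By \eqref{eq:shadow} we also have $\mu_k(B(\xi,Ke^{-t}))\le C(K)e^{-\de_kt}$ for every $K$.

\medskip\noindent{\bf Step 2: nonorthogonality.} Let $\xi,\eta\in\La_k$ with $|\xi-\eta|\ge r_0/2$. Let $t,t'$ be large and good for $\xi,\eta$ respectively, with associated points $z_i,z'_j$. Let $S_k$ be the smallest sphere containing $\La_k$. The reflection exchanging $\xi$ and $\eta$ preserves $S_k$, and its linear part is $\mathrm{Id}-2ee^\top$, with $e=(\xi-\eta)/|\xi-\eta|$. So the vectors
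\[
e^t(z_i-z_0),\qquad e^{t'}(\mathrm{Id}-2ee^\top)(z'_j-z'_0)\qquad(1\le i,j\le q)
\]
lie within $O(e^{-t}+e^{-t'})$ of the tangent space $T_\xi S_k$. By (N) this space has dimension less than $2q$, so it does not contain two orthogonal $q$-planes. By compactness, some vector of the first family and some vector of the second have inner product of modulus at least $c$. Fix such $i,j$.

Integrating $\partial_x\partial_y\Phi$, we find constants $\rho\le1$ and $c_2,C_2>0$ with the following property. Whenever $x_0,x_1$ are within $\rho e^{-t}$ of $z_0,z_i$, and $y_0,y_1$ are within $\rho e^{-t'}$ of $z'_0,z'_j$, the quantity
\[
\Delta=\Phi(x_1,y_1)-\Phi(x_1,y_0)-\Phi(x_0,y_1)+\Phi(x_0,y_0)
\]
satisfies $c_2\le e^{t+t'}|\Delta|\le C_2$.

\medskip\noindent{\bf Step 3: good cubes.} Let $L$ be a large integer, to be fixed in Step 4, and put $l=\log L$. We may assume that $|b|$ is large in terms of $L$. Define $T$ by $e^T=C_2|b|$, and let $N=\lfloor T/l\rfloor-1$. For $1\le j\le N$, let $\cI_j$ be nested grids of cubes in $\R^n$ of side $L^{-j}$, and let $\cJ_j$ be nested grids of side $L^je^{-T}$. The children of a cube of $\cI_j$ lie in $\cI_{j+1}$, and those of a cube of $\cJ_{j+1}$ lie in $\cJ_j$.

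For $1\le j<N$ put $W_j=[(j+\frac14)l,(j+\frac34)l]$. Call a point of a cube \emph{central} if its distance to the boundary exceeds $2C_1L^{-1/4}$ times the side. A cube $I\in\cI_j$ is \emph{good} if it has a central point $\xi\in\La_k$ such that $t$ is good for $\xi$ on more than half of $W_j$. A cube $J\in\cJ_{j+1}$ is \emph{good} if it has a central point $\eta\in\La_k$ such that $T-t$ is good for $\eta$ on more than half of $W_j$. Let $\mathbf g$ be the indicator function of the good cubes.

Suppose that $I\in\cI_j$ and $J\in\cJ_{j+1}$ are good and at distance at least $r_0/2$. Then some $t\in W_j$ is good for $\xi$ while $t'=T-t$ is good for $\eta$. We have $t,t'\ge l$, and both $e^{-t}/\side I$ and $e^{-t'}/\side J$ lie in $[L^{-3/4},L^{-1/4}]$. For large $L$, the ball $B(z_i,\rho e^{-t}/2)$ lies in $I$, and every child meeting it lies in $B(z_i,\rho e^{-t})$. The same holds for $J$. By Steps 1 and 2 there are $p=p(L)>0$ and children $I_0,I_1$ of $I$ and $J_0,J_1$ of $J$ such that, for $i=0,1$,
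\begin{equation}\tag{A.1}
\mu_k(I_i)\ge p\mu_k(I),\quad\mu_k(J_i)\ge p\mu_k(J),\quad |x_0-x_1|\le4C_1L^{-1/4}\side I,\quad \frac{c_2}{C_2}\le|b\Delta|\le1
\end{equation}
for all $x_i\in I_i$ and $y_i\in J_i$.

We claim that the grids can be translated so that, outside a set of $\mu_k$-measure $O(e^{-cN})$, every point lies in at least $\frac34(N-1)$ good cubes of each family. By Lemma \ref{lem:LD}, outside such a set the times that are not good fill half of at most $4T/(100\,l)\le(N-1)/8$ of the intervals $W_j$. The same holds for the intervals $T-W_j$. Now translate each family by a vector chosen uniformly in one of its largest cubes. For a fixed point, the positions of the children containing it are independent and uniform. At each level, the child contains a non-central point with probability $O(L^{-1/4})\le1/16$. By Hoeffding's inequality, this happens at more than $(N-1)/8$ levels with probability at most $e^{-cN}$. Fubini's theorem proves the claim.

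Set $F$ and $G$ equal to zero on the exceptional set, at a cost $O(e^{-cN})$. After splitting the integral into $O_L(1)$ parts, we may also assume that $F$ lives on one cube $I_*\in\cI_1$ and $G$ on one cube $J_*\in\cJ_N$, at distance at least $r_0/2$. From now on we consider only subcubes of these with positive measure.

\medskip\noindent{\bf Step 4: one step of the induction.} This step follows \cite{DJ,BLT}. Let $y_J$ be the center of $J$. For $x\in I_*$, $I\in\cI_j$ and $J\in\cJ_j$ put
\begin{gather*}
G_J(x)=\frac1{\mu_k(J)}\int_Je^{ib(\Phi(x,y)-\Phi(x,y_J))}G(y)\,d\mu_k(y),\\
a(I,J)=\max\Big(\sup_I|G_J|,\ \vartheta\side(I)\sup_I|\nabla G_J|\Big).
\end{gather*}
Since $\side(I)\side(J)=e^{-T}$, we can choose $\vartheta>0$, independent of $L$, so that $\vartheta\side(I)$ times the $x$-gradient of the phase is at most $1/4$. In particular $a(I,J)\le1$.

Let $I\in\cI_j$ and $J\in\cJ_{j+1}$, and let $I',J'$ range over their children. Put $\pi_{J'}=\mu_k(J')/\mu_k(J)$ and $Z^2=\sum\pi_{J'}a(I,J')^2$. We claim that, for a constant $\lambda<1$,
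\begin{equation}\tag{A.2}
\sum_{I'}\frac{\mu_k(I')}{\mu_k(I)}\,a(I',J)^2\le\lambda^{\mathbf g(I)\mathbf g(J)}Z^2.
\end{equation}
We have $G_J=\sum\pi_{J'}e^{i\psi_{J'}}G_{J'}$, where $\psi_{J'}(x)=b(\Phi(x,y_{J'})-\Phi(x,y_J))$. So on $I'$ we get $|G_J|\le Z$ and $\vartheta\side(I')|\nabla G_J|\le(\frac14+\frac1L)Z\le Z/2$. Thus $a(I',J)\le Z$ in all cases.

Suppose that $I$ and $J$ are good, and that $a(I_i,J)^2>(1-\epsilon)Z^2$ for both $i=0,1$, where $\epsilon\le p/100$. Then there are $x_i\in I_i$ with $|G_J(x_i)|^2>(1-\epsilon)Z^2$. The identity
\[
\sum\pi_{J'}|e^{i\psi_{J'}}G_{J'}-G_J|^2+\sum\pi_{J'}\big(a(I,J')^2-|G_{J'}|^2\big)=Z^2-|G_J|^2
\]
has nonnegative terms on the left. Evaluating it at $x_i$ gives, for $J'=J_0$ and $J'=J_1$,
\[
|e^{i\psi_{J'}(x_i)}G_{J'}(x_i)-G_J(x_i)|\le\sqrt{\epsilon/p}\,Z,\qquad a(I,J')\le2Z.
\]
By (A.1), the second bound gives $|G_{J'}(x_0)-G_{J'}(x_1)|\le CL^{-1/4}Z$. Hence, for both choices of $J'$,
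\[
e^{i(\psi_{J'}(x_1)-\psi_{J'}(x_0))}=G_J(x_1)/G_J(x_0)+O(L^{-1/4}+\sqrt{\epsilon/p}).
\]
It follows that $|e^{ib\Delta}-1|\le C(L^{-1/4}+\sqrt{\epsilon/p})$ with $y_i=y_{J_i}$, where $C$ is independent of $L$. Fix $L$ large, and then $\epsilon$ small. This contradicts (A.1), so (A.2) holds with $\lambda=1-p\epsilon$.

\medskip\noindent{\bf Step 5: iteration.} Let $\mathbf n(\cdot)$ be the number of good strict ancestors of a cube, and put
\[
\Theta_j=\sum_{I\in\cI_j,\ J\in\cJ_j}\lambda^{\mathbf n(J)-\mathbf n(I)}\mu_k(I)\mu_k(J)\,a(I,J)^2 .
\]
We have $\mathbf n(I')=\mathbf n(I)+\mathbf g(I)$ and $\mathbf n(J')=\mathbf n(J)+\mathbf g(J)$. Also $\mathbf g(I)\mathbf g(J)\ge\mathbf g(I)+\mathbf g(J)-1$. So (A.2) gives $\Theta_{j+1}\le\lambda^{-1}\Theta_j$.

Every $J\in\cJ_1$ on which $G\not\equiv0$ has $\mathbf n(J)\ge\frac34(N-1)$. Hence $\Theta_1\le\lambda^{3(N-1)/4}$, and so $\Theta_N\le\lambda^{-(N-1)/4}$. Every $I\in\cI_N$ on which $F\not\equiv0$ has $\mathbf n(I)\ge\frac34(N-1)$. By Cauchy--Schwarz, the integral in Proposition \ref{prop:FUP} is at most
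\[
\mu_k(J_*)\int|F|\,|G_{J_*}|\,d\mu_k\le\big(\lambda^{3(N-1)/4}\Theta_N\big)^{1/2}\le\lambda^{(N-1)/4}.
\]
Since $N\asymp\log|b|$, this proves the proposition. \qed

\end{document}
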